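\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title[Prescribed Minimal Period]{Existence and Continuation of Periodic Orbits\\ with Prescribed Minimal Period\\ in Three-Dimensional Systems}
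\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The global Hopf bifurcation theorems yield solutions of a given period $T$, but they do not guarantee that $T$ is the minimal period. We determine the dimensions in which this can be guaranteed. For $C^1$-families in $\R^3$, a nonzero Hopf index and a priori bounds force an unknotted periodic orbit of minimal period exactly $T$. An explicit example shows that in every dimension $n\ge4$ a whole interval of minimal periods can be missing. The proof uses an integer index which counts unknotted orbits and subtracts the pairs with linking number $\pm1$. The Fuller index and the orbit index of Mallet-Paret and Yorke do not suffice, because they also change when an orbit of minimal period $T/2$ is present.
\end{abstract}

\maketitle

\section{Introduction}

Our first goal is to describe the minimal periods of the periodic solutions of
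\begin{equation}\label{sys}
\dot x=f(x,\lambda),
\end{equation}
where $f\in C^1(\R^n\times\R,\R^n)$. Consider the simplest global situation. There is exactly one equilibrium with a pair of purely imaginary eigenvalues $\pm i\beta$. This pair is simple and crosses the imaginary axis transversally, and no other eigenvalue lies on the axis. For every $T$, the periodic orbits of period at most $T$ fill a bounded subset of $\R^n\times\R$.

By the global Hopf bifurcation theorem of Alexander and Yorke \cite{AY78}, see also Chow and Mallet-Paret \cite{CM}, every $T>2\pi/\beta$ is then a period of a non-stationary solution of \eqref{sys}. This solution may be a shorter orbit traversed several times. The question is whether $T$ must also occur as a \emph{minimal} period.

Much of the later theory was developed to control this defect. Mallet-Paret and Yorke \cite{MY} followed minimal periods along the ``snakes'' of generic families, on which the period may jump by a factor of two. For general families, Chow, Mallet-Paret and Yorke \cite{CMY} and Alligood and Yorke \cite{AlY} worked with virtual periods; see Fiedler \cite{F88,F19} for accounts and extensions. These results say that virtual periods, and in low dimensions minimal periods, are unbounded. They do not say that a given number is a minimal period. To our knowledge this question has remained open for every $n\ge3$.

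We answer it for all $n$. If $n=3$, every $T>2\pi/\beta$ is the minimal period of an unknotted orbit. More generally, this holds whenever the Hopf points of period less than $T$ have nonzero total index. No genericity is assumed, and the equilibria may be degenerate. If $n\ge4$, the answer is negative.

Our second goal is continuation with control of the minimal period. We give conditions under which the periodic orbits of a three-dimensional flow cannot be removed by a homotopy unless some orbit passes through minimal period exactly $T$. They cover M\"obius orbits, that is, saddles with negative multipliers. In dimension four such orbits need not continue globally, see Alligood, Mallet-Paret and Yorke \cite{AMY}.

The indices of Fuller \cite{Fu} and of \cite{MY,CMY} are linear in the orbits. They compensate for a period doubling by a weight on the shorter orbit, and therefore they change when that orbit crosses the period $T/2$. We attach the compensating weight to the \emph{pair} formed by the two orbits. This is possible in dimension three, where the pair is recognized by its linking number. The use of linking numbers in continuation goes back to Alexander and Yorke \cite{AY83}, which is the closest earlier work. See also Kent and Elgin \cite{KE}, and \cite{GHS} for the knots and links created in generic bifurcations. Approximation by generic families is the method of \cite{MY,CMY}.

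The paper is arranged as follows.

Section \ref{prelim} fixes the notation, recalls two known theorems and defines the Hopf index.

Section \ref{limits} describes limits of periodic orbits. Its main result is Lemma \ref{multiple}, on unknotted orbits close to a multiply covered orbit.

In Section \ref{appl} we apply these lemmas to a count of finitely many orbits, and compute its change along a homotopy in Lemma \ref{key}.

Section \ref{main} contains the main results. The index is constructed in Subsection \ref{sind}. Existence is proved in Subsection \ref{sexi}, see Theorem \ref{existence} and Corollary \ref{global}. Continuation is treated in Subsection \ref{scon}, see Theorem \ref{continuation}.

In Section \ref{illu} we apply the results to the FitzHugh--Nagumo equations and to flows on $S^3$, and we give the counterexample for $n\ge4$.

\section{Preliminaries}\label{prelim}

Throughout Sections \ref{prelim}--\ref{main}, $M$ is $\R^3$ or $S^3$, with a fixed oriented trivialization of $TM$. Vector fields $X$ on $M$ and families $f:M\times\R\to\R^3$ are of class $C^1$, and we put $f_\lambda=f(\cdot,\lambda)$. Convergence and neighbourhoods refer to the $C^1$-topology on compact sets. A periodic orbit is always non-stationary, and from now on its \emph{period} is its minimal period.

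Let $\gamma$ be a periodic orbit and let $A$ be its linearized Poincar\'e map. It is a $2\times2$ matrix with $\det A>0$, and its eigenvalues are the \emph{multipliers}. The orbit is \emph{nondegenerate} if $1$ is not a multiplier. In this case its \emph{sign} is
\[
\eps(\gamma)=\sign\det(Id-A).
\]
If $\eps(\gamma)=-1$, the multipliers satisfy $0<\mu_1<1<\mu_2$. An eigenvector, transported by the linearized flow, then defines a field of normal directions along $\gamma$. The \emph{twist} $\tw(\gamma)\in\Z$ is the linking number of $\gamma$ with its push-off in these directions. Independent eigenvectors give nowhere parallel fields, so the twist does not depend on the eigenvector.

The $(m,j)$-\emph{cable} of a knot $\delta$ is the simple closed curve on the boundary of a tubular neighbourhood of $\delta$ which runs $m$ times along $\delta$ and has linking number $j$ with $\delta$. The integers $m$ and $j$ are coprime.

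\begin{Theorem}[see \cite{Ro}]\label{cable}
If $m\ge2$ and the $(m,j)$-cable of $\delta$ is unknotted, then $\delta$ is unknotted and $|j|=1$.
\end{Theorem}

A real $3\times3$ matrix has at most one pair of non-real eigenvalues. Hence, on the open set where $D_xf$ has such a pair $\alpha\pm i\beta$ with $\beta>0$, the functions $\alpha$ and $\beta$ are continuous. A \emph{center} is a point $(x,\lambda)$ of this set with $f=0$ and $\alpha=0$. Its \emph{period} is $2\pi/\beta$. For $T>0$ let
\[
\cP_T(f)\subset M\times\R
\]
be the union of the centers of period at most $T$ and the unknotted periodic orbits of period at most $T$.

\begin{Definition}\label{hopfindex}
Let $\Omega\subset M\times\R$ be open and bounded. Suppose that no center of period at most $T$ lies on $\partial\Omega$, and that no center in $\Omega$ has period $T$. The centers in $\Omega$ of period less than $T$ form a compact set $Z$. The \emph{Hopf index} is the Brouwer degree
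\[
\cH(f,\Omega,T)=\deg_B\big((f,\alpha),N,0\big),
\]
where $N$ is any open neighbourhood of $Z$ with closure in $\Omega\cap\{\beta>2\pi/T\}$.
\end{Definition}

The Hopf index does not change under small perturbations of $f$. Suppose that $D_xf$ is invertible at a center, and that $\alpha$ has a nonzero derivative $\alpha'$ with respect to $\lambda$ along the curve of equilibria. Then the contribution of this center, called its \emph{index}, is
\begin{equation}\label{centerindex}
\sign(\alpha'\det D_xf)=\sign(\alpha'\nu),
\end{equation}
where $\nu$ is the real eigenvalue of $D_xf$. Up to a sign convention this is the center index of \cite{MY}.

We shall use the following description of generic families. The local bifurcations that occur in it are treated in \cite{Ku}.

\begin{Theorem}[\cite{So,MY}]\label{generic}
Every family can be approximated by smooth families, called \emph{generic}, with the following properties. Each periodic orbit $\delta$, at a parameter $\lambda_0$, is of one of three types.
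\begin{enumerate}
\item[(0)] No multiplier of $\delta$ is a root of unity.
\item[(1)] (Saddle-node.) One multiplier is $1$ and the other is not a root of unity. For $\lambda$ on one side of $\lambda_0$ there are exactly two orbits close to $\delta$ with period close to that of $\delta$. They are nondegenerate and have opposite signs. For the remaining $\lambda$ near $\lambda_0$ there is no such orbit other than $\delta$.
\item[(2)] (Period doubling.) One multiplier is $-1$ and the other is not a root of unity. For $\lambda$ on one side of $\lambda_0$ there is exactly one orbit close to $\delta$ with approximately twice its period, and it is nondegenerate. For the remaining $\lambda$ near $\lambda_0$ there is none.
\end{enumerate}
At each center, at a parameter $\lambda_0$, we have $\alpha'\nu\ne0$ and a nondegenerate Hopf bifurcation takes place. For $\lambda$ on one side of $\lambda_0$ there is exactly one small orbit with period close to $2\pi/\beta$, and for the remaining $\lambda$ near $\lambda_0$ there is none. This orbit bounds a disc in a two-dimensional center manifold. Its multiplier $\mu>0$ along the center manifold satisfies $\sign(1-\mu)=\sign\alpha(\lambda)$, and its other multiplier is close to $e^{2\pi\nu/\beta}$.
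\end{Theorem}

We also use the Kupka--Smale theorem: every vector field can be approximated by fields all of whose periodic orbits are hyperbolic.

\section{Limits of Periodic Orbits}\label{limits}

In this section $X_n\to X$, and $\gamma_n$ is a periodic orbit of $X_n$ with period $\tau_n$. Let $\delta$ be a periodic orbit of $X$ with period $\tau$, and let $m\ge1$. We write $\gamma_n\to m\delta$ if $\tau_n\to m\tau$ and suitable solutions on $\gamma_n$ converge locally uniformly to a solution on $\delta$. For $m=1$ we write $\gamma_n\to\delta$.

The first lemma is a special case of the closedness of virtual periods \cite{CMY}. We include the short proof.

\begin{Lemma}\label{alternative}
Suppose that the $\gamma_n$ lie in a compact set and that the $\tau_n$ are bounded. Then, along a subsequence, either $\gamma_n\to m\delta$ for some $m$ and $\delta$, or $\gamma_n$ shrinks to a center of $X$ whose period is $\lim\tau_n$.
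\end{Lemma}

\begin{proof}
We may assume that $\tau_n\to\tau_*$ and that solutions $x_n$ on $\gamma_n$ converge to a solution $x$. If $\tau_*>0$ and $x$ is not constant, the first case holds.

Otherwise $\gamma_n$ shrinks to a point, and we work in a chart. The functions $v_n=\dot x_n/\max|\dot x_n|$ solve $\dot v_n=DX_n(x_n)v_n$, have mean zero and satisfy $\max|v_n|=1$. Their derivatives are bounded, so $\tau_*>0$ and $x$ is an equilibrium. A subsequence of $v_n$ converges to a non-constant solution of $\dot v=DX(x)v$ with $v(t+\tau_*)=v(t)$. Thus $x$ is a center and $\tau_*=2\pi k/\beta$ for some integer $k\ge1$.

Since the third eigenvalue is real, every periodic solution $w$ of this linear equation satisfies $w(t+2\pi/\beta)=w(t)$. Suppose that $k\ge2$. The differences $x_n(\cdot+\tau_n/k)-x_n$ do not vanish. After normalization a subsequence converges to a periodic solution $w\neq0$, and telescoping gives
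\[
0=\sum_{l=0}^{k-1}w(t+2\pi l/\beta)=k\,w(t).
\]
This is a contradiction, so $k=1$.
\end{proof}

Now fix a periodic orbit $\delta$ of $X$. Choose a thin solid torus $V\cong\R/\Z\times D^2$ around $\delta$, with oriented coordinates $(\theta,y)$, such that $\dot\theta>0$ on $V$, $\delta$ is a graph $y=p(\theta)$, and the circles $y=\mathrm{const}$ have linking number zero with each other. Orbits of $X_n$ in $V$ are graphs of solutions of
\begin{equation}\label{planar}
y'=F_n(\theta,y),
\end{equation}
where $F_n\to F$ in $C^1$. If $\gamma_n\to m\delta$, then for large $n$ the orbit $\gamma_n$ is the graph of a solution $y_n$ with least integer period $m$, and $y_n\to p$. Consider the linearized equation
\begin{equation}\label{lin}
w'=D_yF(\theta,p(\theta))\,w ,
\end{equation}
and let $A$ be its monodromy matrix. We shall use three elementary facts.

\medskip
\noindent(F1) If $y_n\ne\tilde y_n$ are $k$-periodic solutions of \eqref{planar} converging to $p$, then a subsequence of $(y_n-\tilde y_n)/|y_n(0)-\tilde y_n(0)|$ converges uniformly to a nonzero $k$-periodic solution of \eqref{lin}. Indeed, the difference solves a linear equation whose coefficients converge to those of \eqref{lin}.

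\medskip
\noindent(F2) All nonzero solutions of \eqref{lin} for which $w(k)$ is a positive multiple of $w(0)$ have the same winding number $\wind_k(w)\in\Z$ on $[0,k]$. Indeed, two solutions are either proportional or nowhere parallel.

\medskip
\noindent(F3) Let two disjoint closed curves in $V$ be the graphs of functions $y$ and $\tilde y$, where $y$ has least integer period $m$. If $\tilde y$ has period $1$, their linking number is $\wind_m(y-\tilde y)$. If $\tilde y$ has least integer period $m$, it is
\[
\sum_{l=0}^{m-1}\wind_m\big(y-\tilde y(\cdot+l)\big).
\]
This is the usual formula for the linking number of closed braids.

\begin{Lemma}\label{simple}
Suppose that $\gamma_n\to\delta$. Then the following hold for large $n$.
\begin{enumerate}
\item $\gamma_n$ is isotopic to $\delta$ in $V$.
\item If $\delta$ is nondegenerate, then $\gamma_n$ is its unique continuation and $\eps(\gamma_n)=\eps(\delta)$. If this sign is $-1$, then $\tw(\gamma_n)=\tw(\delta)$.
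\item If $\gamma_n'\ne\gamma_n$ are orbits of $X_n$ with $\gamma_n'\to\delta$, and $\eps(\gamma_n)=-1$, then $\lk(\gamma_n,\gamma_n')=\tw(\gamma_n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Both curves are graphs over $\R/\Z$, which gives (1). Part (2) follows from the implicit function theorem and the continuity of eigenvectors of simple eigenvalues.

For (3) we may argue along subsequences. By (F3), $\tw(\gamma_n)$ is the winding number of a solution $v_n$ of the equation linearized along $\gamma_n$, with $v_n(1)$ a positive multiple of $v_n(0)$. After normalization, $v_n$ converges to a solution of \eqref{lin} with the same property. By (F1) and (F3), $\lk(\gamma_n,\gamma_n')$ is the winding number of a $1$-periodic solution of \eqref{lin}. The two numbers agree by (F2).
\end{proof}

\begin{Lemma}\label{multiple}
Suppose that the $\gamma_n$ are unknotted and that $\gamma_n\to m\delta$ with $m\ge2$. Then the following hold.
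\begin{enumerate}
\item $\delta$ is nondegenerate, $\eps(\delta)=1$, and one of its multipliers is a primitive $m$-th root of unity.
\item $\delta$ is unknotted. If $\delta_n\to\delta$ is its continuation, then $|\lk(\gamma_n,\delta_n)|=1$ for large $n$.
\item Let $\gamma_n'\ne\gamma_n,\delta_n$ be periodic orbits of $X_n$ which lie in a fixed compact set and have bounded periods. Then $m$ divides $\lk(\gamma_n,\gamma_n')$ for large $n$.
\item If $\eps(\gamma_n)=-1$ and $n$ is large, then $m$ divides $\tw(\gamma_n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
It suffices to prove each assertion along a subsequence of any given subsequence.

(1) Apply (F1) to $y_n(\cdot+1)-y_n$. By telescoping, the limit $w$ satisfies
\[
(Id+A+\dots+A^{m-1})\,w(0)=0 .
\]
So $A$ has an eigenvalue $\zeta\ne1$ with $\zeta^m=1$. Since $\det A>0$, there are two possibilities. Either the eigenvalues are $\zeta$ and $\bar\zeta\neq\zeta$, or $\zeta=-1$ and both eigenvalues are negative. In both cases $\det(Id-A)>0$.

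Let $d$ be the order of $\zeta$. Both eigenvalues of $A^d$ are positive. If $d<m$, the same argument applied to $y_n(\cdot+d)-y_n$ shows that $A^d$ has an eigenvalue which is a root of unity different from $1$. This is impossible, so $d=m$. In particular, $m$ is determined by $A$. We have not used that $\gamma_n$ is unknotted.

(2) Let $\delta_n$ be the graph of $p_n$. By (F1), the normalized difference $y_n-p_n$ converges to a nonzero $m$-periodic solution $w$ of \eqref{lin}. Put $j=\wind_m(w)$. By (F3), $\lk(\gamma_n,\delta_n)=j$.

If $m\ge3$, then $A$ is conjugate to a rotation of order $m$. If $m=2$, then $Aw(0)=-w(0)$, because $A^2w(0)=w(0)$ and $Id-A$ is invertible. In both cases the vectors $w(\theta),\dots,w(\theta+m-1)$ point in $m$ different directions for every $\theta$. For large $n$ the same is true of $y_n-p_n$.

Hence radial projection from $p_n(\theta)$ in each disc $\{\theta\}\times D^2$ gives an isotopy of $\gamma_n$ onto a simple closed curve on the boundary of a thin tube around $\delta_n$. So $\gamma_n$ is the $(m,j)$-cable of $\delta_n$. By Theorem \ref{cable}, $|j|=1$ and $\delta_n$ is unknotted. Therefore $\delta$ is unknotted too.

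(3) Apply Lemma \ref{alternative} to $\gamma_n'$. If its limit is an equilibrium, or an orbit different from $\delta$, choose $V$ so thin that $\gamma_n'\cap V=\emptyset$ for large $n$. The curve $\gamma_n$ is homologous to $m\delta$ in $V$, so $\lk(\gamma_n,\gamma_n')=m\lk(\delta,\gamma_n')$.

Otherwise $\gamma_n'\to m'\delta$. We have $m'\ne1$ because $\gamma_n'\ne\delta_n$, and then $m'=m$ by the proof of (1). By (F1) and (F2), each of the $m$ terms of the sum in (F3) equals $j$. Thus $\lk(\gamma_n,\gamma_n')=mj$.

(4) Apply (F3) to $\gamma_n$ and a sufficiently close push-off in an eigendirection $v_n$. The terms with $l\ne0$ are $\wind_m(y_n-y_n(\cdot+l))$, and they equal $j$ by (F1) and (F2). The term with $l=0$ is $\wind_m(v_n)$. After normalization, $v_n$ converges to a solution $v$ of \eqref{lin} with $v(m)$ a positive multiple of $v(0)$, so this term also equals $j$. Thus $\tw(\gamma_n)=mj$.
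\end{proof}

\begin{Corollary}\label{closed}
Suppose that $g^n\to f$. Every bounded sequence of points $z_n\in\cP_T(g^n)$ has a subsequence converging to a point of $\cP_T(f)$. In particular, $\cP_T(f)$ is closed, provided that the orbits through a convergent sequence of its points remain bounded.
\end{Corollary}

Here ``bounded'' means that the orbits through the points $z_n$ lie in a fixed compact set.

\begin{proof}
A limit of centers of period at most $T$ is a center of period at most $T$. For orbits, use Lemmas \ref{alternative}, \ref{simple}(1) and \ref{multiple}(2).
\end{proof}

\section{Applications of the Limit Lemmas}\label{appl}

Let $\cO$ be a finite set of nondegenerate unknotted periodic orbits of a vector field. For $k\in\Z$ put $\langle k\rangle=1$ if $|k|=1$, and $\langle k\rangle=0$ otherwise. Define
\begin{equation}\label{count}
I(\cO)=\sum_{\gamma\in\cO}\eps(\gamma)
-\sum_{\{\gamma,\gamma'\}\subset\cO}\eps(\gamma)\eps(\gamma')\langle\lk(\gamma,\gamma')\rangle
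-\sum_{\substack{\gamma\in\cO\\ \eps(\gamma)=-1}}\langle\tw(\gamma)\rangle .
\end{equation}
The second sum runs over unordered pairs of distinct orbits, and $I(\emptyset)=0$.

We call $\gamma\in\cO$ \emph{negligible} in $\cO$ if the following three conditions hold.
\begin{itemize}
\item There is exactly one $\delta\in\cO\setminus\{\gamma\}$ with $|\lk(\gamma,\delta)|=1$. We call it the \emph{partner} of $\gamma$.
\item $\eps(\delta)=1$.
\item Either $\eps(\gamma)=1$ or $|\tw(\gamma)|\ne1$.
\end{itemize}
A negligible orbit remains negligible in every subset of $\cO$ which contains both it and its partner.

\begin{Lemma}\label{rules}
\leavevmode
\begin{enumerate}
\item If $\gamma$ is negligible in $\cO$, then $I(\cO)=I(\cO\setminus\{\gamma\})$.
\item Let $\gamma_\pm\in\cO$ satisfy $\eps(\gamma_\pm)=\pm1$ and $\lk(\gamma_+,\gamma_-)=\tw(\gamma_-)$. If $\gamma_+$ and $\gamma_-$ have the same linking number with each remaining orbit, then $I(\cO)=I(\cO\setminus\{\gamma_+,\gamma_-\})$.
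\item Let $\gamma\in\cO$ have linking number zero with all other orbits of $\cO$, and twist zero if $\eps(\gamma)=-1$. Then $I(\cO)=I(\cO\setminus\{\gamma\})+\eps(\gamma)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (1) the terms of \eqref{count} which involve $\gamma$ add up to $\eps(\gamma)-\eps(\gamma)\eps(\delta)=0$. In (2) the two signs cancel, and so do the pairs formed with the remaining orbits. What is left is $\langle\lk(\gamma_+,\gamma_-)\rangle-\langle\tw(\gamma_-)\rangle=0$. Part (3) is immediate.
\end{proof}

For a bounded open set $U\subset M$, let $\cO(X,U,T)$ be the set of unknotted orbits of $X$ of period at most $T$ which are contained in $U$. We say that $X$ is \emph{regular} for $(U,T)$ if two conditions hold. First, $\overline U$ contains no center of period at most $T$. Second, every unknotted orbit of period at most $T$ contained in $\overline U$ is hyperbolic, lies in $U$ and has period less than $T$.

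\begin{Lemma}\label{regular}
If $X$ is regular for $(U,T)$, then $\cO(X,U,T)$ is finite. Every field $Y$ close to $X$ is also regular, and $I(\cO(Y,U,T))=I(\cO(X,U,T))$.
\end{Lemma}

\begin{proof}
Let $X_n\to X$, and let $\gamma_n\subset\overline U$ be unknotted orbits of $X_n$ of period at most $T$. By Lemma \ref{alternative} and Corollary \ref{closed}, a subsequence satisfies $\gamma_n\to m\delta$ with $\delta\in\cO(X,U,T)$. Since $\delta$ is hyperbolic, $m=1$ by Lemma \ref{multiple}(1). So $\gamma_n$ is the continuation of $\delta$.

Taking $X_n=X$ gives the finiteness. For $Y$ close to $X$, the unknotted orbits in $\overline U$ of period at most $T$ are exactly the continuations of the orbits in $\cO(X,U,T)$. Their signs, twists and linking numbers are unchanged by Lemma \ref{simple}.
\end{proof}

\begin{Definition}\label{admissible}
Let $\Omega$ be a bounded, relatively open subset of $M\times[a,b]$, with relative boundary $\partial\Omega$ and slices $\Omega_\lambda$. The triple $(f,\Omega,T)$ is \emph{admissible} if
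\begin{enumerate}
\item[(A1)] $\cP_T(f)\cap\partial\Omega=\emptyset$;
\item[(A2)] $\Omega$ contains no center of period $T$ and no unknotted orbit of period $T$;
\item[(A3)] $\Omega_a$ and $\Omega_b$ contain no center of period at most $T$.
\end{enumerate}
A triple $(X,U,T)$ is admissible if the constant family on $U\times[0,1]$ is admissible.
\end{Definition}

For an admissible triple, $\cH(f,\Omega,T)$ is defined by Definition \ref{hopfindex}, applied to $\Omega\cap(M\times(a,b))$. Note that (A2) allows orbits of period $T/2$, $T/3$, and so on.

\begin{Lemma}\label{key}
Let $(f,\Omega,T)$ be admissible. There is a neighbourhood $\cN$ of $f$ with the following property. If $g\in\cN$, $g_a$ is regular for $(\Omega_a,T)$ and $g_b$ is regular for $(\Omega_b,T)$, then
\begin{equation}\label{balance0}
I(\cO(g_b,\Omega_b,T))-I(\cO(g_a,\Omega_a,T))=-\cH(f,\Omega,T).
\end{equation}
\end{Lemma}

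\begin{proof}
Write $\cO_\lambda=\cO(g_\lambda,\Omega_\lambda,T)$.

\smallskip
\emph{Step 1.} We claim that there are an open neighbourhood $\cN$ of $f$ and a number $\eta\in(0,T/4)$ such that every $g\in\cN$ has the following properties.
\begin{enumerate}
\item[(a)] Every center of $g$ in $\overline\Omega$ of period at most $T$ lies in $\Omega$, has period less than $T$, and has parameter in $(a,b)$. Moreover, $\cH(g,\Omega,T)=\cH(f,\Omega,T)$.
\item[(b)] Every unknotted orbit of $g$ of period at most $T$ which is contained in $\overline\Omega$ lies in $\Omega$.
\item[(c)] Suppose that $\cO_\lambda$ is a finite set of nondegenerate orbits. Then every $\gamma\in\cO_\lambda$ of period greater than $T-\eta$ is negligible in $\cO_\lambda$, and its partner has period less than $3T/4$.
\end{enumerate}

Properties (a) and (b) follow from (A1)--(A3), Corollary \ref{closed} and the stability of the Brouwer degree.

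If (c) fails for all $\cN$ and $\eta$, there are $g^n\to f$, $\lambda_n\to\lambda$ and orbits $\gamma_n$ of $g^n_{\lambda_n}$ which violate it and whose periods tend to $T$. Apply Lemma \ref{alternative}. The limit lies in $\cP_T(f)\cap\overline\Omega$, and hence in $\Omega$. By (A2) it is not a center, and it is not an orbit covered once. So $\gamma_n\to m\delta$ with $m\ge2$.

For large $n$ the continuation $\delta_n$ is unknotted, lies in $\Omega$, has sign $1$ and has period close to $T/m$. By Lemma \ref{multiple}, $\gamma_n$ is negligible with partner $\delta_n$. This contradiction proves the claim.

\smallskip
\emph{Step 2.} Let $g\in\cN$ have regular ends. By Theorem \ref{generic} and Lemma \ref{regular}, we may assume that $g$ is generic. Fix $\lambda_0\in[a,b]$.

The centers of period at most $T$ in $\Omega_{\lambda_0}$ are isolated, so they are finite in number. The set $\cO_{\lambda_0}$ is finite as well. Otherwise Lemma \ref{alternative} would give an accumulation of orbits at the parameter $\lambda_0$, which Theorem \ref{generic} and Lemma \ref{multiple}(1) exclude.

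Let $\lambda\ne\lambda_0$ be close to $\lambda_0$. By the same three results and (b), $\cO_\lambda$ is a finite set of nondegenerate orbits. Each of them is close to one of these centers, or to an $m$-fold cover of some $\delta\in\cO_{\lambda_0}$ of period $\tau$, where $m\in\{1,2\}$ and $m\tau\le T$. We divide $\cO_\lambda$ into five classes:
\begin{enumerate}
\item[(i)] the orbits with $m\tau=T$;
\item[(ii)] the orbits with $m=2$ and $2\tau<T$;
\item[(iii)] the orbits with $m=1$, $\tau<T$ and $\delta$ of type (1);
\item[(iv)] the small orbits close to centers;
\item[(v)] the orbits with $m=1$, $\tau<T$ and $\delta$ nondegenerate.
\end{enumerate}
We remove the first four classes in this order.

By (c), the orbits of class (i) are negligible and their partners are not in class (i). By Lemma \ref{rules}(1), removing them one at a time does not change $I$.

By Lemma \ref{multiple}, applied to $g_\lambda\to g_{\lambda_0}$, the orbits of class (ii) are negligible and their partners are in class (v). Removing them does not change $I$ either.

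The orbits of class (iii) come in pairs $\gamma_\pm$ of opposite signs. Both orbits of a pair are isotopic to $\delta$ in a tube which no other remaining orbit meets. By Lemma \ref{simple}(3), $\lk(\gamma_+,\gamma_-)=\tw(\gamma_-)$. By Lemma \ref{rules}(2), these pairs can be removed without changing $I$.

An orbit of class (iv) lies in a small ball which no other remaining orbit meets. It bounds a disc in the center manifold, and the tangent planes of that manifold define an eigendirection along it. So its twist is zero if its sign is $-1$, and Lemma \ref{rules}(3) applies.

Finally, class (v) consists of the continuations of all orbits in the set $\cO'$ of nondegenerate orbits of $\cO_{\lambda_0}$ of period less than $T$. By Lemma \ref{simple} its count is $I(\cO')$. Altogether,
\begin{equation}\label{local}
I(\cO_\lambda)=I(\cO')+\sum_{\gamma\ \text{of class (iv)}}\eps(\gamma).
\end{equation}

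\smallskip
\emph{Step 3.} By (a), each center under consideration has period less than $T$. Its small orbit is unknotted, so it belongs to $\cO_\lambda$ whenever it exists. By Theorem \ref{generic}, the sign of this orbit is $-\sign\nu\cdot\sign\alpha(\lambda)$.

If the orbit exists for $\lambda>\lambda_0$, it appears as $\lambda$ increases, and its sign is $-\sign(\nu\alpha')$. If it exists for $\lambda<\lambda_0$, it disappears, and its sign is $\sign(\nu\alpha')$. In both cases its contribution to \eqref{local} changes by $-\sign(\nu\alpha')$.

Thus $I(\cO_\lambda)$ is constant on each side of $\lambda_0$ near $\lambda_0$. By \eqref{centerindex}, its jump at $\lambda_0$ is minus the sum of the indices of the centers of period less than $T$ in $\Omega_{\lambda_0}$. At the ends $a$ and $b$ we have $\cO'=\cO_{\lambda_0}$ by regularity, and there are no such centers. Covering $[a,b]$ by finitely many of these neighbourhoods and using (a), we obtain \eqref{balance0}.
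\end{proof}

\section{Periodic Orbits with Prescribed Minimal Period}\label{main}

\subsection{The Index}\label{sind}

Let $(X,U,T)$ be admissible. There are regular fields arbitrarily close to $X$. To see this, approximate $X$ by a field with only hyperbolic periodic orbits. These are countable in number, so after multiplying the field by a constant close to $1$ none of them has period $T$. The remaining conditions of regularity follow from Corollary \ref{closed}.

If $Y_0$ and $Y_1$ are regular and sufficiently close to $X$, then the family $(1-\lambda)Y_0+\lambda Y_1$ is close to the constant family $X$, whose Hopf index is zero. By Lemma \ref{key}, $I(\cO(Y_0,U,T))=I(\cO(Y_1,U,T))$. This justifies the following definition.

\begin{Definition}
For an admissible triple put $I(X,U,T)=I(\cO(Y,U,T))$, where $Y$ is any regular field sufficiently close to $X$.
\end{Definition}

\begin{Theorem}\label{index}
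The index has the following properties.
\begin{enumerate}
\item If $X$ is regular, then $I(X,U,T)$ is given by formula \eqref{count}.
\item If $I(X,U,T)\ne0$, then $U$ contains an unknotted orbit of $X$ of period less than $T$.
\item If $(f,\Omega,T)$ is admissible, then
\begin{equation}\label{balance}
I(f_b,\Omega_b,T)-I(f_a,\Omega_a,T)=-\cH(f,\Omega,T).
\end{equation}
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (1) is Lemma \ref{regular}.

If $U$ contains no orbit as in (2), then $\cO(Y,U,T)=\emptyset$ for all $Y$ close to $X$, by Corollary \ref{closed} and admissibility. So the index is zero.

For (3), note that both end triples are admissible. Choose regular fields $Y_a$ and $Y_b$ close to $f_a$ and $f_b$, and apply Lemma \ref{key} to
\[
g_\lambda=f_\lambda+\frac{b-\lambda}{b-a}(Y_a-f_a)+\frac{\lambda-a}{b-a}(Y_b-f_b).\qedhere
\]
\end{proof}

\subsection{Existence of Periodic Orbits}\label{sexi}

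We can now prove the main theorem.

\begin{Theorem}\label{existence}
Let $f$ be a $C^1$-family of vector fields on $\R^3$ or $S^3$. Let $T>0$, and let $\Omega\subset M\times\R$ be open and bounded. Assume that
\begin{enumerate}
\item[(i)] $\partial\Omega$ meets no center of period at most $T$ and no unknotted periodic orbit of minimal period at most $T$;
\item[(ii)] no center in $\Omega$ has period $T$;
\item[(iii)] $\cH(f,\Omega,T)\ne0$.
\end{enumerate}
Then $\Omega$ contains an unknotted periodic orbit of minimal period exactly $T$.
\end{Theorem}

\begin{proof}
Choose $a<b$ with $\overline\Omega\subset M\times(a,b)$. If there is no such orbit, then $(f,\Omega,T)$ is admissible. The slices $\Omega_a$ and $\Omega_b$ are empty, so the left-hand side of \eqref{balance} is zero. This contradicts (iii).
\end{proof}

\begin{Corollary}\label{global}
Let $f\in C^1(\R^3\times\R,\R^3)$. Suppose that $f$ has finitely many centers, with periods $T_1,\dots,T_q$ and indices $h_1,\dots,h_q$. Let $T\notin\{T_1,\dots,T_q\}$, and suppose that the unknotted periodic orbits of minimal period at most $T$ fill a bounded subset of $\R^3\times\R$. If
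\[
\sum_{T_i<T}h_i\ne0,
\]
then \eqref{sys} has, for some $\lambda$, an unknotted periodic orbit of minimal period $T$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{existence} with $\Omega$ a large ball.
\end{proof}

\begin{Remark}
For $q=1$ and $h_1\ne0$, Corollary \ref{global} answers the question of the Introduction for $n=3$: under the a priori bounds, every $T>T_1$ is a minimal period. The corollary is also informative when the total index vanishes and the branch is bounded. If $q=2$, $h_1=-h_2\ne0$ and $T_1<T_2$, then the same bounds make every $T\in(T_1,T_2)$ a minimal period.
\end{Remark}

\subsection{Continuation of Periodic Orbits}\label{scon}

\begin{Theorem}\label{continuation}
Let $\Omega\subset M\times[0,1]$ be bounded and relatively open. Assume that
\begin{enumerate}
\item[(i)] $\overline\Omega$ contains no center of period at most $T$;
\item[(ii)] $\partial\Omega$ meets no unknotted orbit of minimal period at most $T$;
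\item[(iii)] $(f_0,\Omega_0,T)$ is admissible and $I(f_0,\Omega_0,T)\ne0$.
\end{enumerate}
Then one of the following holds.
\begin{enumerate}
\item[(C1)] For every $\lambda\in[0,1]$, the slice $\Omega_\lambda$ contains an unknotted orbit of $f_\lambda$ of minimal period less than $T$.
\item[(C2)] For some $\lambda\in(0,1]$, the slice $\Omega_\lambda$ contains an unknotted orbit of $f_\lambda$ of minimal period exactly $T$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Suppose that (C2) fails. Then the restriction of the family to each interval $[0,\lambda]$ is admissible and has Hopf index zero. By \eqref{balance}, $I(f_\lambda,\Omega_\lambda,T)=I(f_0,\Omega_0,T)\ne0$. Now (C1) follows from Theorem \ref{index}(2).
\end{proof}

\begin{Remark}
Suppose that $f_0$ is regular and that $\cO(f_0,\Omega_0,T)$ consists of a single orbit. By \eqref{count} the index is $1$, $-1$ or $-2$, so it is never zero. In particular, Theorem \ref{continuation} applies to an unknotted M\"obius orbit, whose orbit index in the sense of \cite{MY} vanishes. Compare \cite{AY83}.
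\end{Remark}

\section{Illustration}\label{illu}

We give two applications, and then show that the restriction on the dimension cannot be removed.

\begin{Example}[Wave trains of every wavelength]
Consider the FitzHugh--Nagumo equations
\begin{equation}\label{fhn}
u_t=u_{xx}+g(u)-v,\qquad v_t=\kappa u .
\end{equation}
Here $\kappa>0$ is arbitrary, and $g\in C^1(\R)$ satisfies
\[
g(0)=0,\qquad g'(0)=\beta^2>0,\qquad ug(u)\le Ku^2-ku^4
\]
for some $K,k,\beta>0$. An example is $g(u)=u(1-u)(u+a)$ with $a>0$. We claim that \emph{for every $T>2\pi/\beta$ there is a travelling wave of \eqref{fhn} with minimal wavelength $T$.}

Functions of $x+ct$, with $c=e^\lambda$, solve \eqref{fhn} if and only if
\begin{equation}\label{tw}
u'=w,\qquad w'=cw-g(u)+v,\qquad v'=\kappa u/c .
\end{equation}
The only equilibrium is the origin, with characteristic polynomial $\mu^3-c\mu^2+\beta^2\mu-\kappa/c$. It is a center exactly when $c^2=\kappa/\beta^2$, and then its period is $2\pi/\beta$. At this point $\nu=c$ and
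\[
\frac{d\mu}{dc}\Big|_{\mu=i\beta}=\frac{\beta}{\beta+ic}.
\]
The real part is positive, so the index is $1$.

Consider a periodic orbit of \eqref{tw} of period at most $T$, and take integrals over one period. The third equation gives $\int u=\int uv=0$. Multiplying the second equation by $u$ and by $u'$, we get
\[
\int u'^2+k\int u^4\le K\int u^2,\qquad c^2\int u'^2=\kappa\int u^2 .
\]
Together with Wirtinger's inequality, these give $\kappa/K\le c^2\le\kappa T^2/4\pi^2$.

Since $(\int u^2)^2\le T\int u^4$, they also give $\int u^2\le TK/k$ and $\int u'^2\le TK^2/k$. As $u$ has a zero, it is uniformly bounded. Then $v'$ is bounded and $v$ has the same mean as $g(u)$, so $v$ is bounded. Finally, $w$ has a zero, so it is bounded by Gronwall's inequality.

Corollary \ref{global} now gives an orbit of \eqref{tw} of minimal period $T$, which proves the claim.
\end{Example}

\begin{Example}[Deformations of the Hopf field]
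Let $X_H(z)=iz$ on $S^3\subset\C^2$. All its orbits have period $2\pi$, so $(X_H,S^3,T)$ is admissible for every $T>2\pi$.

For small $s>0$, the field $X_H+s\nabla|z_1|^2$ has exactly two periodic orbits, namely $\{z_1=0\}$ and $\{z_2=0\}$. They are hyperbolic and unknotted, both have sign $1$, and their linking number is $\pm1$. Hence
\[
I(X_H,S^3,T)=2-1=1 .
\]

Let $f_\lambda$ be a $C^1$-homotopy of nowhere vanishing fields from $X_H$ to a field without periodic orbits; aperiodic fields on $S^3$ exist by \cite{Kup}. By Theorem \ref{continuation}, \emph{every} $T>2\pi$ is the minimal period of an unknotted orbit of some $f_\lambda$.
\end{Example}

\begin{Example}[A gap in dimension four]\label{counter}
We construct a smooth family on $\R^4=\C^2$ with the following properties.
\begin{enumerate}
\item The origin is the only equilibrium. It has eigenvalues on the imaginary axis only for $\lambda=0$. These are the simple eigenvalues $\pm2i$, and they cross the axis transversally.
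\item For every $T$, the periodic orbits of period at most $T$ fill a bounded subset of $\C^2\times\R$.
\item No periodic orbit has minimal period in $(4\pi/3,\,8\pi/3)$.
\end{enumerate}
The period of the center is $\pi$, so the analogue of Corollary \ref{global} fails. Adding the equations $\dot y=-y$, $y\in\R^{n-4}$, gives the same conclusion for every $n\ge4$.

Let $\psi\ge0$ be a smooth function with $\psi=0$ on $[-10,10]$ and $\psi(\lambda)\to\infty$ as $|\lambda|\to\infty$. Put
\[
q_\lambda(\sigma)=(\sigma-1)(\sigma-4)+\psi(\lambda),\qquad Q_\lambda(\sigma)=\int_0^\sigma q_\lambda ,
\]
\[
W_\lambda(z)=\frac\lambda2|z_1|^2+\frac14|z_1|^4-\frac12\operatorname{Re}(z_1^2\bar z_2)+\frac12Q_\lambda(|z_2|^2).
\]
The function $W_\lambda$ is invariant under the action $(z_1,z_2)\mapsto(e^{i\phi}z_1,e^{2i\phi}z_2)$. Consider
\begin{equation}\label{four}
\dot z=-\nabla W_\lambda(z)+\omega(z,\lambda)\,(iz_1,2iz_2),
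\end{equation}
where $\omega>0$ is an invariant function to be chosen.

Along solutions we have $\frac{d}{dt}W_\lambda=-|\nabla W_\lambda|^2$. Hence the origin is the only equilibrium, and the periodic orbits are exactly the circles of nonzero critical points of $W_\lambda$. The minimal period is $2\pi/\omega$ if $z_1\ne0$, and $\pi/\omega$ if $z_1=0$. The critical points are the solutions of
\[
(\lambda+|z_1|^2)z_1=\bar z_1z_2,\qquad 2q_\lambda(|z_2|^2)z_2=z_1^2 .
\]

The nonzero critical points with $z_1=0$ satisfy $q_\lambda(|z_2|^2)=0$. This forces $1\le|z_2|\le2$ and $\psi(\lambda)\le9/4$. So they form a bounded set $\Gamma_0\subset\C^2\times\R$.

If $z_1\ne0$, put $s=\lambda+|z_1|^2$. After a rotation making $z_1$ real, the equations become
\[
z_2=s,\qquad |z_1|^2=2s\,q_\lambda(s^2).
\]
For $|\lambda|\le10$ this requires $s\in(-2,-1)\cup(0,1)\cup(2,\infty)$. Let $\Gamma_1$ be the set of these critical points with $|\lambda|\le10$ and $s\in(0,1)$. On $\Gamma_1$ we have $|z_1|^2<8$ and $|\lambda|<8$, so $\Gamma_1$ is bounded. Let $\Gamma_2$ be the set of all other critical points with $z_1\ne0$. On $\Gamma_2$ we have $|\lambda|>10$ or $s\notin[-1,2]$.

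Choose a smooth function $\omega_0(s,\lambda)$ with values in $[3/4,2]$ such that
\[
\omega_0=2\ \text{ on }[0,1]\times[-8,8],\qquad \omega_0=\tfrac34\ \text{ if }|\lambda|\ge10\text{ or }s\notin(-1,2).
\]
Put $\omega=\omega_0(s,\lambda)\,\chi(|z|^2+\lambda^2)$. Here $\chi$ is smooth, takes values in $(0,1]$, tends to $0$ at infinity, and equals $1$ on an interval $[0,R]$ so large that $\chi=1$ on $\Gamma_0\cup\Gamma_1$.

The minimal periods are then at most $4\pi/3$ on $\Gamma_0$, equal to $\pi$ on $\Gamma_1$, and at least $8\pi/3$ on $\Gamma_2$. On $\Gamma_2$ they tend to infinity as $|z|+|\lambda|\to\infty$. This proves (2) and (3).

The eigenvalues at the origin are $-\lambda\pm i\omega$ and $-4-\psi(\lambda)\pm2i\omega$, and $\omega(0,0)=2$. This proves (1).

In this example the Hopf branch $\Gamma_1$ ends by halving its period on $\Gamma_0$. The orbits of $\Gamma_0$ then slow down and emit doubled orbits that are already long. By Theorem \ref{existence}, linking rules out this way of skipping periods in dimension three.
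\end{Example}

\end{document}
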